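\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{theon}{Theorem}
\newtheorem{corn}[theon]{Corollary}
\renewcommand{\thetheon}{\Alph{theon}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathrm H}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\M}{\mathfrak M}
\newcommand{\OO}{\mathrm O}

\title{Algebraicity of Hodge isometries between hyperk\"ahler varieties with Lagrangian fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that every rational Hodge isometry between the second cohomology groups of two deformation equivalent projective hyperk\"ahler manifolds with $b_2\geq5$ is algebraic, provided that both manifolds have Lagrangian fibrations. The deformation type is arbitrary.
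\end{abstract}

\section*{Introduction}

Let $X$ be a projective hyperk\"ahler manifold. The Hodge structure $\HH^2(X,\Q)$ carries the Beauville--Bogomolov form, and we write
\[ T(X):=\NS(X)^\perp\subset \HH^2(X,\Q) \]
for its transcendental part. If $X'$ is another such manifold, the Hodge conjecture predicts that any Hodge isometry $T(X)\to T(X')$ is induced by an algebraic cycle on $X\times X'$. For K3 surfaces this was a question of Shafarevich. It was answered by Mukai \cite{Muk87} when the Picard number is at least $11$, by Nikulin \cite{Nik88} when there is a non-zero isotropic divisor class, and in general by Buskin \cite{Bus19} and Huybrechts \cite{Huy19}. A proof of the full Hodge conjecture for products of K3 surfaces is announced in the preprint \cite{OAI26}.

In higher dimension, Markman \cite{Mar24} settled the case of manifolds of ${\rm K3}^{[n]}$ type, and Varesco \cite{Var23} that of generalised Kummer type; see also \cite{FF26}. Their arguments rest on features of these particular families: sheaves on K3 surfaces in the first case, an algebraic Kuga--Satake correspondence in the second. For an arbitrary deformation type the isometries are known to be motivated, by the work of Andr\'e \cite{And96}, but we are not aware of a general algebraicity result. The purpose of this article is to prove one, which is the analogue of Nikulin's theorem in all dimensions.

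We call a non-zero element $\ell\in\NS(X)\otimes\Q$ a \emph{fibration class} if, by parallel transport to some hyperk\"ahler manifold $Y$, it can be turned into a multiple of the pull-back of an ample class under a Lagrangian fibration of $Y$. Thus $X$ has a fibration class whenever $X$ itself has a Lagrangian fibration.

\begin{theon}\label{main}
Let $X$ and $X'$ be deformation equivalent projective hyperk\"ahler manifolds with $b_2\geq5$, each of which has a fibration class. For symplectic forms $\sigma$ on $X$ and $\sigma'$ on $X'$, the following conditions are equivalent.
\begin{enumerate}
\item[{\rm (1)}] There is a Hodge isometry $\varphi\colon T(X)\to T(X')$ such that $\varphi(\sigma)=\sigma'$.
\item[{\rm (2)}] There are a smooth projective variety $Z$ and generically finite morphisms $f\colon Z\to X$, $f'\colon Z\to X'$ of the same degree $d$ such that $f^*\sigma=f'^*\sigma'$.
\end{enumerate}
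When they hold, $\varphi$ is the restriction of $d^{-1}f'_*f^*$. In particular, $\varphi$ is algebraic.
\end{theon}

\begin{corn}\label{cor:H2}
For $X$ and $X'$ as in Theorem \ref{main}, every Hodge isometry $\HH^2(X,\Q)\to\HH^2(X',\Q)$ is algebraic. If the endomorphism field of $T(X)$ is a CM field, then every Hodge endomorphism of $\HH^2(X,\Q)$ is algebraic.
\end{corn}

The SYZ conjecture asserts that a non-trivial nef line bundle with isotropic class on a hyperk\"ahler manifold has a power which defines a Lagrangian fibration. It holds for the four known series of deformation types, namely ${\rm K3}^{[n]}$, ${\rm Kum}_n$, OG6 and OG10 \cite{Mar14,Mat17,MR21,MO22}.

\begin{corn}\label{cor:SYZ}
In a deformation type with $b_2\geq5$ which satisfies the SYZ conjecture, for example {\rm OG10}, Theorem \ref{main} and Corollary \ref{cor:H2} hold for all projective manifolds with a non-zero isotropic divisor class. In particular, they hold for all those of Picard number at least $5$.
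\end{corn}

Condition (2) says more than algebraicity: the isometry comes from a single irreducible Lagrangian subvariety of the product, which is a $K$-correspondence in the sense of Voisin \cite{Voi04}. By passing through Hilbert schemes we obtain this sharper form of the theorem of Buskin and Huybrechts for all projective K3 surfaces.

\begin{corn}\label{cor:K3}
Conditions {\rm (1)} and {\rm (2)} of Theorem \ref{main} are equivalent for any two projective K3 surfaces.
\end{corn}

Our proof uses the Tate--Shafarevich twists of a Lagrangian fibration, in the form of degenerate twistor deformations. These were introduced by Markman \cite{Mar14} and Verbitsky \cite{Ver15}, and studied further in \cite{BDV22,AR21}. Two projective twists of one fibration have rational maps of finite degree to the same abelian scheme, and this gives a correspondence between them. The key point is that one can twist until a second fibration class appears, then twist with respect to that class, and so on. Going round a triangle of fibration classes in this way produces a reflection, and every rational reflection of the relevant quadratic space occurs (Proposition \ref{prop:hol}). We then conclude by the Cartan--Dieudonn\'e theorem, as in \cite{Bus19,Huy19,Mar24}. The idea of twisting in order to acquire a second fibration was used for a different purpose by Kamenova, Lu and Verbitsky \cite{KLV14}.

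In dimension greater than $2$ the method does not reach manifolds whose N\'eron--Severi lattice is anisotropic. We also make no claim about cohomology in degrees other than $2$.

\medskip

\noindent{\bf Question.} Are conditions (1) and (2) equivalent for deformation equivalent projective hyperk\"ahler manifolds of dimension at least $4$ and Picard number $1$?

\subsection*{Notation and conventions}

\begin{itemize}
\item Varieties are irreducible and defined over $\C$. Generically finite morphisms are understood to be dominant. A linear map between rational cohomology groups is \emph{algebraic} if it is induced by an algebraic cycle with rational coefficients.
\item A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold $X$ whose space of holomorphic $2$-forms is spanned by a symplectic form. Its dimension is denoted by $2n$, and its Beauville--Bogomolov form by $(\ ,\ )$. By the Fujiki relation,
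\begin{equation}\label{fujiki}
\int_X\sigma^n\wedge\bar\sigma^n=c\,(\sigma,\bar\sigma)^n
\end{equation}
for any symplectic form $\sigma$, where $c>0$ depends only on the deformation type.
\item A Lagrangian fibration is a surjective holomorphic map $\pi\colon X\to B$ with connected fibres, where $B$ is a normal projective variety of dimension $n$, such that the smooth fibres are Lagrangian. These fibres are complex tori. The pull-back of an ample class on $B$ is non-zero and isotropic.
\item For a rational quadratic space $W$ we put
\[ D(W):=\{u\in W\otimes\C : (u,u)=0,\ (u,\bar u)>0\}. \]
We do not divide by scalars. If $W$ has signature $(2,k)$, then $D(W)$ has two connected components, which are exchanged by complex conjugation.
\end{itemize}

\section{Symplectic correspondences}

We fix a deformation type of hyperk\"ahler manifolds with $b_2\geq5$.

\begin{defi}
Let $X$ and $X'$ be projective manifolds of this type, with symplectic forms $\sigma$ and $\sigma'$. The pairs $(X,\sigma)$ and $(X',\sigma')$ are \emph{linked} if there are a smooth projective variety $Z$ and generically finite morphisms $f\colon Z\to X$, $f'\colon Z\to X'$ with $f^*\sigma=f'^*\sigma'$.
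\end{defi}

This is an equivalence relation. For transitivity, take a resolution of a component of the fibre product which dominates the middle manifold.

\begin{lem}\label{lem:coh}
Suppose that $(X,\sigma)$ and $(X',\sigma')$ are linked by $(Z,f,f')$. Then $(\deg f')^{-1}f'_*f^*$ restricts to the unique morphism of Hodge structures $\varphi\colon T(X)\to T(X')$ with $\varphi(\sigma)=\sigma'$. It is an isometry if and only if $\deg f=\deg f'$.
\end{lem}

\begin{proof}
We have $f'_*f^*\sigma=f'_*f'^*\sigma'=(\deg f')\sigma'$. The space $T(X)$ is the smallest rational subspace of $\HH^2(X,\Q)$ whose complexification contains $\sigma$. Hence $\varphi$ maps $T(X)$ onto $T(X')$, and a rational linear map on $T(X)$ is determined by its value on $\sigma$.

Let $\varphi^\dagger$ be the adjoint of $\varphi$. Then $\varphi^\dagger\varphi$ is a Hodge endomorphism of $T(X)$, and it multiplies $\sigma$ by the positive number $\lambda=(\sigma',\bar\sigma')/(\sigma,\bar\sigma)$. So $\varphi$ is an isometry exactly when $\lambda=1$. Integrating over $Z$ and using \eqref{fujiki} gives $\deg f=\lambda^n\deg f'$.
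\end{proof}

Let $\Lambda$ be the Beauville--Bogomolov lattice of our deformation type, and let $V=\Lambda\otimes\Q$. The signature of $V$ is $(3,b_2-3)$. Fix a connected component $\M$ of the moduli space of marked manifolds $(X,\mu)$ of this type, where $\mu\colon\HH^2(X,\Z)\to\Lambda$ is an isometry. Every manifold of the given type has a marking which puts it in $\M$, and parallel transport of markings preserves $\M$. We use markings to identify $\HH^2(X,\C)$ with $V\otimes\C$, and say that $(X,\mu)$ has \emph{period} $\sigma\in D(V)$ if $\sigma$ spans $\HH^{2,0}(X)$. We can then regard $\sigma$ as a symplectic form on $X$. Let $\Gamma\subset\OO(\Lambda)$ be the stabiliser of $\M$.

We need the following well-known results.

\begin{theo}\label{theo:torelli}
\begin{enumerate}
\item[{\rm (1)}] The period map $\M\to D(V)/\C^\times$ is a surjective local isomorphism.
\item[{\rm (2)}] If two points of $\M$ have the same period $\sigma$, then there is a bimeromorphic map between the two manifolds which preserves the form $\sigma$.
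\item[{\rm (3)}] The group $\Gamma$ has finite index in $\OO(\Lambda)$.
\item[{\rm (4)}] A manifold with period $\sigma$ is projective if and only if $\sigma$ is orthogonal to a vector of $V$ of positive square.
\end{enumerate}
\end{theo}

\begin{proof}
Parts (1) and (4) are in \cite{Bea83,Huy99}. For (3) see \cite{Ver13} or \cite[Theorem 1.1]{BL22}. In (2), the two points are inseparable by Verbitsky's Torelli theorem \cite{Ver13}. By a theorem of Huybrechts, the identification given by the markings is then induced by a cycle which is the sum of the graph of a bimeromorphic map and of components dominating neither factor; see \cite[Theorems 2.2 and 3.2]{Mar11}. The latter components act as zero on holomorphic forms.
\end{proof}

Call $\sigma\in D(V)$ \emph{projective} if it satisfies the condition in (4). For projective periods $\sigma,\sigma'$ we write $\sigma\sim\sigma'$ if $(X,\sigma)$ and $(X',\sigma')$ are linked, where $X$ and $X'$ underlie points of $\M$ with these periods. By (1) and (2), this is a well-defined equivalence relation.

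Changing the marking shows that
\begin{equation}\label{gamma}
\sigma\sim\gamma\sigma\qquad\text{for all }\gamma\in\Gamma.
\end{equation}
A hyperk\"ahler manifold and its complex conjugate are members of one twistor family, so complex conjugation preserves $\M$. Therefore $\sigma\sim\sigma'$ implies $\bar\sigma\sim\bar\sigma'$.

The next proposition allows us to construct links for general periods only.

\begin{prop}\label{prop:spread}
Let $W$ be a rational quadratic space of signature $(2,k)$, and let $i,j\colon W\to V$ be isometric embeddings. Then $i(u)$ and $j(u)$ are projective for all $u\in D(W)$. If the set
\[ \Sigma=\{u\in D(W): i(u)\sim j(u)\} \]
is not meagre, then $\Sigma=D(W)$.
\end{prop}

\begin{proof}
The orthogonal complements of $i(W)$ and $j(W)$ contain positive vectors, which gives the first claim.

By Theorem \ref{theo:torelli} (1), every point of $D(W)$ lies in an open ball $U$ which carries two families $(X_u)$ and $(X'_u)$ of marked manifolds in $\M$, with periods $i(u)$ and $j(u)$. Put $Y_u=X_u\times X'_u$, and identify the (co)homology groups of all the $Y_u$. After shrinking $U$ we can choose K\"ahler forms $\kappa_u$ on $Y_u$ which vary continuously with $u$. The class of the holomorphic form
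\[ \tau_u={\rm pr}_1^*\,i(u)-{\rm pr}_2^*\,j(u) \]
on $Y_u$ depends linearly on $u$.

Let $z\in\HH_{4n}(Y_u,\Z)$ be a class of positive degree over the first factor. The effective cycles of class $z$ in the fibres $Y_u$ are parametrised by a complex space over $U$, a part of the relative Barlet space. Those lying over a compact subset of $U$ have bounded volume, so this space is proper over $U$ by Bishop's theorem; see \cite{Fuj78}. By Remmert's theorem its image is a closed analytic subset of $U$. Hence so is
\[ \Sigma_z=\{u\in U: z\text{ is the class of an effective cycle in }Y_u,\text{ and }[\tau_u]\cap z=0\}. \]

We claim that $\Sigma\cap U$ is the union of the sets $\Sigma_z$. If $(Z,f,f')$ is a link at $u$, then $u\in\Sigma_z$ for $z=(f,f')_*[Z]$. Conversely, let $u\in\Sigma_z$, and let $\sum a_rZ_r$ be an effective cycle of class $z$. Then
\[ \sum_r a_r\int_{Z_r}\tau_u\wedge\bar\tau_u\wedge\kappa_u^{2n-2}=0. \]
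Each integrand is non-negative, and vanishes only where the restriction of $\tau_u$ does. So $\tau_u$ restricts to zero on the smooth locus of every $Z_r$. Some $Z_r$ is generically finite over $X_u$. On this component the pull-back of $j(u)$ equals that of $i(u)$, which is generically non-degenerate. Thus $Z_r$ is also generically finite over $X'_u$, and a resolution of $Z_r$ is a link.

It follows that $\Sigma\cap U$ is a countable union of closed analytic subsets of $U$, so it is either meagre or equal to $U$. By Baire's theorem, the same alternative holds for any two balls which meet. Since $\Sigma$ is not meagre, it contains one connected component of $D(W)$. Being stable under complex conjugation, it contains the other.
\end{proof}

\section{Degenerate twistor deformations}

Let $X$ be a hyperk\"ahler manifold, not necessarily projective, with a symplectic form $\sigma$ and a Lagrangian fibration $\pi\colon X\to B\subset\mathbb P^N$. Let $\theta$ be the pull-back to $X$ of a non-zero real multiple of the Fubini--Study form. For $t\in\C$ put
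\[ \sigma_t=\sigma+t\theta. \]
Let $B^\circ\subset B$ be a smooth, dense, Zariski open subset over which $\pi$ is a submersion, and let $X^\circ=\pi^{-1}(B^\circ)$. The following lemma is due to Verbitsky \cite{Ver15}; see also \cite{BDV22}. We recall the short argument.

\begin{lem}\label{lem:twist}
The form $\sigma_t$ is holomorphic symplectic for a unique complex structure $X_t$ on the differentiable manifold $X$. The map $\pi\colon X_t\to B$ is holomorphic, and the complex structures on its fibres over $B^\circ$ do not depend on $t$.
\end{lem}

\begin{proof}
At a point of $X^\circ$ we can write $\sigma=\sum w_a\wedge dz_a$ and $\theta=\sum h_{ab}\,dz_a\wedge d\bar z_b$. Here the $z_a$ are local coordinates on $B^\circ$, and the $w_a,dz_a$ form a basis of the covectors of type $(1,0)$. Hence
\[ \sigma_t=\sum_a w_{a,t}\wedge dz_a,\qquad w_{a,t}=w_a-t\sum_b h_{ab}\,d\bar z_b. \]
This gives $\sigma_t^{n+1}=0$ and $\sigma_t^n\wedge\bar\sigma_t^n=\sigma^n\wedge\bar\sigma^n$ on $X^\circ$, and so on $X$ by continuity. The kernel of $\sigma_t$ in the complexified tangent bundle is therefore the $(0,1)$-part of an almost complex structure, which is integrable because $\sigma_t$ is closed.

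On $X^\circ$ the covectors of type $(1,0)$ for this structure are spanned by the $w_{a,t}$ and $dz_a$. Thus $\pi$ is holomorphic on a dense open set, hence everywhere. Finally, $w_{a,t}$ and $w_a$ have the same restriction to a fibre.
\end{proof}

For small $t$ the manifold $X_t$ is K\"ahler, by the stability theorem of Kodaira and Spencer. If $(X,\mu)\in\M$, then for such $t$ the pair $(X_t,\mu)$ is a point of $\M$ with period $\sigma+t[\theta]$.

\begin{prop}\label{prop:twist}
Let $s$ and $t$ be small. If $X_s$ and $X_t$ are both projective, then $(X_s,\sigma_s)$ and $(X_t,\sigma_t)$ are linked.
\end{prop}

\begin{proof}
The smooth projective morphisms $X_s^\circ\to B^\circ$ and $X_t^\circ\to B^\circ$ are torsors under their relative Albanese schemes. By Lemma \ref{lem:twist}, both give the same variation of Hodge structure $H=R^1\pi_*\Z$ on $B^\circ$. Abelian schemes over a smooth complex variety are equivalent to polarisable integral variations of type $\{(-1,0),(0,-1)\}$ \cite[(4.4.3)]{Del71}. So we can identify the two Albanese schemes with a single abelian scheme $A\to B^\circ$, compatibly with $H$.

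After shrinking $B^\circ$, both torsors have finite \'etale multisections, so they are killed by a common integer $m\geq1$. We obtain finite \'etale $B^\circ$-morphisms
\[ g_s\colon X_s^\circ\to A,\qquad g_t\colon X_t^\circ\to A, \]
given on each fibre by multiplication by $m$, up to a translation. They act on $R^k\pi_*\Q=\bigwedge^kH_\Q$ as multiplication by $m^k$. Hence they induce isomorphisms of rational Leray spectral sequences, and isomorphisms of mixed Hodge structures on rational cohomology.

For a smooth variety $U$, write $I(U)=F^2\cap W_2\subset\HH^2(U,\C)$. This is the $(2,0)$-part of Deligne's splitting, which is respected by morphisms of mixed Hodge structures. By \cite[\S3.2]{Del71}, taking cohomology classes identifies the space of holomorphic $2$-forms on any smooth compactification of $U$ with $I(U)$. In particular $I(X_s^\circ)=\C\sigma_s$, so $I(A)$ has dimension one. There are thus non-zero forms $\omega_s,\omega_t\in I(A)$ such that
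\[ g_s^*\omega_s=\sigma_s,\qquad g_t^*\omega_t=\sigma_t. \]

Let us show that $\omega_s=\omega_t$. Denote the Leray filtration on $\HH^2$ by $L^2\subset L^1$, so that $L^2$ is the image of $\HH^2(B^\circ,\C)$, and $L^1/L^2\subset\HH^1(B^\circ,H_\C)$. The forms $\sigma_s$ and $\sigma_t$ on the differentiable manifold $X^\circ$ vanish on the fibres, and their difference is pulled back from $B^\circ$. Their classes therefore lie in $L^1$, and have the same image $e\in\HH^1(B^\circ,H_\C)$. It follows that $\omega_s$ and $\omega_t$ lie in $L^1$ and both have image $e/m$. Hence $\omega_s-\omega_t\in L^2$.

If this difference were non-zero, then $I(A)$, and with it $I(X_s^\circ)$, would be contained in $L^2$. In that case $\sigma_s$ would be the pull-back of a form in $I(B^\circ)$, which is impossible because $\sigma_s$ is non-degenerate.

So the pull-backs of $\sigma_s$ and $\sigma_t$ to $X_s^\circ\times_AX_t^\circ$ are equal. A connected component of this fibre product is finite \'etale over both factors. A smooth projective compactification of it, to which the two projections extend, is the required link.
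\end{proof}

We now restate this in terms of periods. Call a non-zero $\ell\in V$ a \emph{fibration vector} if, for some point of $\M$, it is a multiple of the pull-back of an ample class under a Lagrangian fibration. The set of fibration vectors is stable under $\Gamma$ and under $\Q^\times$. If $(X,\mu)\in\M$, then $\mu$ sends fibration classes of $X$ to fibration vectors.

For a non-zero isotropic $\ell\in V$, let $V_\ell=\ell^\perp/\Q\ell$. This quadratic space has signature $(2,b_2-4)$. For $b\in\ell^\perp$ we have the Eichler transvection
\[ E_{\ell,b}(x)=x+(x,b)\ell-(x,\ell)b-\tfrac12(b,b)(x,\ell)\ell. \]
The map $b\mapsto E_{\ell,b}$ defines a homomorphism $V_\ell\to\OO(V)$. By Theorem \ref{theo:torelli} (3), it sends some lattice of full rank in $V_\ell$ into $\Gamma$.

\begin{prop}\label{prop:line}
Let $\ell$ be a fibration vector. If $\sigma$ and $\sigma'$ are projective periods which are orthogonal to $\ell$ and have the same image in $D(V_\ell)$, then $\sigma\sim\sigma'$.
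\end{prop}

\begin{proof}
Choose a positive vector $h\in V$ orthogonal to $\sigma$. The orthogonal complement of $\sigma,\bar\sigma,h$ is negative definite, so $(h,\ell)\neq0$. Hence the projection $\langle\ell,h\rangle^\perp\to V_\ell$ is an isometry. Let $i\colon V_\ell\to V$ be its inverse, and define $j$ in the same way using $\sigma'$. Then $\sigma=i(u_0)$ and $\sigma'=j(u_0)$, where $u_0$ is their common image. By Proposition \ref{prop:spread}, it suffices to show that $i(u)\sim j(u)$ for a non-meagre set of $u\in D(V_\ell)$.

Matsushita \cite{Mat16} proved that a Lagrangian fibration persists under all small deformations in which the pull-back of an ample class stays of type $(1,1)$. So there is a non-empty open subset of $D(V)\cap\ell^\perp$ consisting of periods of points of $\M$ which have a Lagrangian fibration with class proportional to $\ell$. Its image $O$ in $D(V_\ell)$ is open.

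Let $O'$ be the set of $u\in O$ such that the real plane $\Pi_u$ spanned by ${\rm Re}\,u$ and ${\rm Im}\,u$ contains no non-zero rational vector. Since $\dim V_\ell\geq3$, the complement of $O'$ in $O$ is meagre. If $u\in O'$ and $L\subset V_\ell$ is a lattice of full rank, then the subgroup $(u,L)$ is dense in $\C$. For otherwise a non-zero real linear form on $\C$ would take integer values on it. This would give a non-zero $w\in\Pi_u$ with $(w,L)\subset\Z$, and such a $w$ is rational. (This density argument is taken from \cite{Mar14}.)

Fix $u\in O'$, and choose a point $(X,\mu)\in\M$ with a fibration as above whose period $\sigma_0$ lies over $u$. Normalise $\theta$ so that $[\theta]=\ell$. The periods $i(u)$ and $j(u)$ lie on the line $\sigma_0+\C\ell$, on which $E_{\ell,b}$ acts as translation by $(u,b)\ell$. By density, there are $\gamma,\gamma'\in\Gamma$ such that
\[ \gamma\, i(u)=\sigma_0+s\ell,\qquad \gamma' j(u)=\sigma_0+t\ell, \]
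with $s$ and $t$ as small as we like. These periods are projective, so $X_s$ and $X_t$ are projective. Proposition \ref{prop:twist} and \eqref{gamma} now give $i(u)\sim j(u)$.
\end{proof}

\section{Triangles of fibration vectors}

Let $\ell$ be a fibration vector. Every $u\in D(V_\ell)$ lifts to a projective period orthogonal to $\ell$: take the lift orthogonal to some hyperbolic plane containing $\ell$. By Proposition \ref{prop:line}, the class of such a lift under $\sim$ depends only on $\ell$ and $u$. We denote it by $[\ell,u]$.

If $\ell$ and $m$ are fibration vectors with $(\ell,m)\neq0$, the two projections
\[ V_\ell\longleftarrow\langle\ell,m\rangle^\perp\longrightarrow V_m \]
are isometries. They define an isometry $p_{m,\ell}\colon V_\ell\to V_m$. The lift of $u$ to $\langle\ell,m\rangle^\perp\otimes\C$ is a projective lift of both $u$ and $p_{m,\ell}(u)$, so that
\begin{equation}\label{switch}
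[\ell,u]=[m,p_{m,\ell}(u)].
\end{equation}

\begin{lem}\label{lem:opp}
For any non-zero isotropic vectors $\ell,\ell'\in V$ there is a $\gamma\in\Gamma$ such that $(\ell,\gamma\ell')\neq0$.
\end{lem}

\begin{proof}
The quadric of isotropic lines has a rational point, so its rational points are Zariski dense. We can thus find an isotropic $e\in V$ orthogonal to neither $\ell$ nor $\ell'$. Choose $b\in e^\perp$ with $(b,b)\neq0$ and $E_{e,b}\in\Gamma$. Then $(\ell,E_{e,kb}\ell')$ is a polynomial in $k$ in which the coefficient of $k^2$ is $-\frac12(b,b)(\ell',e)(\ell,e)\neq0$. It is therefore non-zero for some integer $k$.
\end{proof}

\begin{prop}\label{prop:hol}
Let $\ell$ be a fibration vector. Then $[\ell,u]=[\ell,gu]$ for all $u\in D(V_\ell)$ and all rational isometries $g\in\OO(V_\ell)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:opp} there is a fibration vector $m$ with $(\ell,m)=1$. Identify $V_\ell$ with $\langle\ell,m\rangle^\perp$. The isometries $g$ for which the statement holds form a group. So by the Cartan--Dieudonn\'e theorem we may assume that $g$ is the reflection in a vector $b\in\langle\ell,m\rangle^\perp$ with $(b,b)\neq0$.

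Replacing $b$ by a multiple does not change $g$, so we may also assume that $E_{\ell,b}\in\Gamma$. Then
\[ m'=E_{\ell,b}(m)=m-b-\tfrac12(b,b)\ell \]
is a fibration vector. We have $(\ell,m')=1$ and $(m,m')=-\frac12(b,b)\neq0$. In view of \eqref{switch}, it remains to check that
\[ p_{\ell,m'}\circ p_{m',m}\circ p_{m,\ell}=g. \]

Let $x\in\langle\ell,m\rangle^\perp$. The representative of $p_{m,\ell}(x)$ orthogonal to $m$ and $m'$ is $x+\alpha m$, where
\[ 0=(x+\alpha m,m')=-(x,b)-\tfrac12\alpha(b,b). \]
Thus $\alpha=-2(x,b)/(b,b)$. The image of $x+\alpha m$ in $V_{m'}$ has the representative
\[ x+\alpha m-\alpha m'=x+\alpha b+\tfrac12\alpha(b,b)\ell, \]
which is orthogonal to $m'$ and $\ell$. Its image in $V_\ell$ is $x+\alpha b=g(x)$.
\end{proof}

\section{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem:coh}, we only need to show that (1) implies that $(X,\sigma)$ and $(X',\sigma')$ are linked. Choose markings which put $X$ and $X'$ in $\M$. The two fibration classes become fibration vectors $\ell$ and $\ell'$, orthogonal to $T(X)$ and $T(X')$ respectively. By Lemma \ref{lem:opp}, we can change the marking of $X'$ so that $(\ell,\ell')\neq0$.

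The spaces $T(X)$ and $T(X')$ are non-degenerate, so the maps
\[ T(X)\longrightarrow V_\ell,\qquad T(X')\longrightarrow V_{\ell'}\xrightarrow{\ p_{\ell,\ell'}\ }V_\ell \]
are isometric embeddings. Let $u,u'\in D(V_\ell)$ be the images of $\sigma,\sigma'$. The class of $\sigma$ is $[\ell,u]$, and by \eqref{switch} the class of $\sigma'$ is $[\ell,u']$. By Witt's theorem, $\varphi$ extends to an isometry $g$ of $V_\ell$, and then $gu=u'$. Proposition \ref{prop:hol} gives $\sigma\sim\sigma'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H2}]
A morphism of Hodge structures $\HH^2(X,\Q)\to\HH^2(X',\Q)$ respects the decompositions into algebraic and transcendental parts. Suppose first that it vanishes on $T(X)$. If $h$ is ample on $X$, the pairing $\int_X xy\,h^{2n-2}$ is non-degenerate on $\NS(X)\otimes\Q$, and $T(X)$ is orthogonal to $\NS(X)$ for it. The morphism can therefore be written as
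\[ x\longmapsto\sum_r\Big(\int_X x\,D_r\,h^{2n-2}\Big)D'_r \]
with $\Q$-divisors $D_r$ on $X$ and $D'_r$ on $X'$, and so it is algebraic. A Hodge isometry differs from a morphism of this kind by the map $d^{-1}f'_*f^*$ of Theorem \ref{main}. This proves the first claim.

Now suppose that the endomorphism field $E$ of $T(X)$ is a CM field. The adjoint involution on $E$ is complex conjugation \cite{Zar83}. The Hodge isometries span a subfield of $E$. For every purely imaginary $x\in E$ this subfield contains $(1+x)/(1-x)$, and hence $x$. So it equals $E$, and the second claim follows in the same way as the first.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SYZ}]
Let $\ell\in\NS(X)$ be non-zero and isotropic. A very general small deformation $Y$ of the pair $(X,\ell)$ has $\NS(Y)\otimes\Q=\Q\ell$. A class in the positive cone of $Y$ is K\"ahler if it is positive on all rational curves \cite{Bou01}. Any curve on $Y$ is dual to a multiple of $\ell$, and $(\ell,\cdot)$ has constant sign on the positive cone. So the K\"ahler cone of $Y$ is the whole positive cone, and one of $\pm\ell$ is nef. The SYZ conjecture for $Y$ now shows that $\ell$ is a fibration class.

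By Meyer's theorem, the indefinite lattice $\NS(X)$ contains a non-zero isotropic vector if its rank is at least $5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
Let $\varphi\colon T(S)\to T(S')$ be a Hodge isometry for projective K3 surfaces $S$ and $S'$, with $\varphi(\sigma)=\sigma'$. By Lemma \ref{lem:coh}, it is enough to link $(S,\sigma)$ and $(S',\sigma')$.

By Witt's theorem the spaces $\NS(S)\otimes\Q$ and $\NS(S')\otimes\Q$ are isometric. So there are divisor classes $h$ and $h'$ with the same square $2n-2$, for some $n\geq2$. By \cite{Bea83} we have an orthogonal decomposition $\HH^2(S^{[n]},\Z)=\HH^2(S,\Z)\oplus\Z\delta$, where $\delta$ is a divisor class of square $2-2n$. Thus $h-\delta$ is isotropic, and similarly for $S'$. Hence Corollary \ref{cor:SYZ} applies to the two Hilbert schemes. Pulling back a link between them along the rational maps $S^n\dashrightarrow S^{[n]}$ and $S'^n\dashrightarrow S'^{[n]}$, we obtain a smooth projective variety $Z$ with generically finite morphisms $(f_1,\ldots,f_n)$ to $S^n$ and $(f'_1,\ldots,f'_n)$ to $S'^n$ such that
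\[ \omega:=\sum_a f_a^*\sigma=\sum_a f_a'^*\sigma'. \]

Choose a point $z\in Z$ at which both morphisms are \'etale. The symplectic space $T_zZ$ has two orthogonal decompositions $\bigoplus P_a=\bigoplus P'_a$ into planes, corresponding to the factors. Choose lines $L_a\subset P_a$. Any Lagrangian subspace is transverse to one of the $2^n$ coordinate Lagrangian subspaces of a symplectic basis. So there are lines $L'_a\subset P'_a$ such that $\omega$ pairs $\bigoplus L_a$ perfectly with $\bigoplus L'_a$. The matrix of this pairing has a non-zero minor of size $n-1$. After renumbering the factors on each side, we may therefore assume that $I=\bigoplus_{a\geq2}L_a$ pairs perfectly with $I'=\bigoplus_{a\geq2}L'_a$. Then $I\oplus I'$ is a symplectic subspace of dimension $2n-2$.

For $a\geq2$ choose a curve $C_a\subset S$ through $f_a(z)$ which is smooth there with tangent line $L_a$. Choose $C'_a\subset S'$ in the same way. The intersection of all the $f_a^{-1}(C_a)$ and $f_a'^{-1}(C'_a)$ is smooth of dimension $2$ at $z$, and its tangent space is the symplectic plane $(I\oplus I')^\perp$. Let $Y$ be a resolution of its component through $z$. For $a\geq2$ the maps $f_a$ and $f'_a$ send $Y$ into curves. So on $Y$ we have $f_1^*\sigma=\omega=f_1'^*\sigma'$, and this form is non-zero. Thus $(Y,f_1,f'_1)$ is a link.
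\end{proof}

\begin{rem}
If one grants the Hodge conjecture for products of K3 surfaces, as announced in \cite{OAI26}, then Corollary \ref{cor:SYZ} shows that \emph{every} morphism of Hodge structures $T(X)\to T(X')$ is algebraic when $X$ and $X'$ are projective of type OG10 and have Picard number at least $5$. Indeed, $T(X)$ has dimension at most $19$, so it embeds in the rational K3 lattice, and is Hodge isometric to $T(S)$ for a projective K3 surface $S$. It is then Hodge isometric to $T(M)$, where $M$ is an O'Grady tenfold constructed from sheaves on $S$ \cite{PR13}. Corollary \ref{cor:SYZ} allows us to replace $X$ by $M$, and likewise for $X'$. The motive of $M$ lies in the tensor category generated by that of $S$ \cite{FFZ21}, which reduces the claim to products of K3 surfaces. None of the results above depends on \cite{OAI26}.
\end{rem}

\end{document}
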